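\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newcommand{\bn}{\mathbb N}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bg}{\mathbb G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\med}{\operatorname{med}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Lipschitz factors of $C[0,1]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

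\begin{abstract}
It is proved that, for a Banach space $Z$, the sum $Z\oplus C[0,1]$ is Lipschitz isomorphic to $C[0,1]$ if and only if $Z$ is a separable absolute Lipschitz retract. This is a Lipschitz version, for Banach spaces, of Toru\'nczyk's factor theorem. It yields a characterization of the spaces Lipschitz isomorphic to $C[0,1]$ among the Banach spaces that contain it. A negative answer is deduced to the question whether uniformly homeomorphic Banach spaces have linearly isomorphic ultrapowers.
\end{abstract}

\maketitle

\section{Introduction}

Two metric spaces $X$ and $Y$ are \emph{Lipschitz isomorphic}, in symbols $X\simeq Y$, if there is a Lipschitz bijection between them with a Lipschitz inverse. Products and sequence spaces carry the supremum metric. Banach spaces are real, $\br_+=[0,\infty)$, and $t^{\pm}=\max\{\pm t,0\}$. We write $C$ for $C[0,1]$. By Milutin's theorem \cite{Milutin}, $C$ is linearly isomorphic to $C(K)$ for every uncountable compact metric space $K$. It is thus also isomorphic to $C\oplus C$, $C\oplus c_0$, $c_0(C)$ and $C([0,1],c_0)$, and these identifications are made without comment.

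\begin{defn}
A metric space is an \emph{absolute Lipschitz retract} if it is the range of a Lipschitz retraction on every metric space that contains it.
\end{defn}

\noindent This property is invariant under Lipschitz isomorphisms and passes to Lipschitz retracts. Lindenstrauss \cite{Lproj} proved that $c_0$ and $C$ have it. We refer to \cite{BLbook} for background.

\medskip

A theorem of Toru\'nczyk \cite{Torunczyk} says that $M\times\ell_2$ is homeomorphic to $\ell_2$ exactly when $M$ is a complete separable absolute retract. The subject of this article is the corresponding question in the Lipschitz category: is there one separable absolute Lipschitz retract that absorbs every Banach space of this class? The first candidate, $c_0$, is ruled out by the theorem of Godefroy, Kalton and Lancien \cite{GKL} that a Banach space Lipschitz isomorphic to $c_0$ is linearly isomorphic to it. We show that $C$ does absorb them all. For every Banach space $Z$,
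$$Z\oplus C\simeq C\quad\Longleftrightarrow\quad Z\text{ is a separable absolute Lipschitz retract}.$$
No isometric assumption is made on $Z$, and its retraction constant may be arbitrarily large.

Lipschitz isomorphic Banach spaces that are not linearly isomorphic were first found by Aharoni and Lindenstrauss \cite{AL}, in the nonseparable setting. Separable examples appeared only recently \cite{OAI1}; see also \cite{Tanaka}. The work closest to ours is \cite{OAI2}, where a separable space $X$ containing no copy of $c_0$ is constructed so that $X\oplus c_0\simeq X$. There the absorbing space is built for the purpose. Here it is the classical space $C$, and all the Banach spaces it absorbs are determined.

\smallskip

Section \ref{tools} contains two constructions in $C$. The first shows that $C$ absorbs intervals and balls of variable radius. The second produces a Lipschitz family, indexed by $C$, of perturbations of the identity of $Z$. Any member of the family can be made locally constant at a given point by a small change of the index.

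\smallskip

The factor theorem is proved in Section \ref{factor}. As in \cite{Torunczyk}, a point of $Z\subset C$ is described by a sequence in which each term is a perturbation of the retraction of the previous one. In the Lipschitz category each step of this recursion costs a constant factor. The locally constant perturbations prevent these factors from accumulating, and a renorming of $C$ then allows us to split off $Z$.

\smallskip

Applications are given in Section \ref{app}. The Banach spaces that contain $C$ and are Lipschitz isomorphic to it are characterized, and the ultrapower problem that arose from the work of Heinrich and Mankiewicz \cite{HM} is answered.

\section{Two constructions in $C[0,1]$}\label{tools}

Let $(E_\pi)_{\pi\in\Pi}$ be a family of subsets of a metric space, indexed by a metric space $\Pi$. A \emph{parametrization} of the family by $F$ is a family of bijections $\Gamma_\pi\colon F\to E_\pi$ such that $(\pi,f)\mapsto(\pi,\Gamma_\pi f)$ is bi-Lipschitz. By the triangle inequality, this holds if and only if the maps $\Gamma_\pi$ are uniformly bi-Lipschitz and the maps $\pi\mapsto\Gamma_\pi f$ are uniformly Lipschitz.

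\subsection{Intervals and balls}

For $R\ge0$ and a bounded real array $v=(v_{n,k})_{n,k\ge1}$ put
$$Y_R(v)=\sup_{n}\ \min\Big\{v_{n,1},\ R+\inf_{k\ge2}v_{n,k}\Big\}.$$
Then $Y_R(0)=0$ and, for every constant $t$,
\begin{equation}\label{Y}
|Y_R(v)-Y_{R'}(v')|\le|R-R'|+\|v-v'\|_\infty,\qquad Y_R(v+t)=Y_R(v)+t.
\end{equation}

\begin{lemma}[Interval absorption lemma]\label{interval}
One has $\br_+\times c_0\simeq c_0$. Moreover, there are maps $N_R\colon c_0(\bn^2)\to c_0$ with $N_R(0)=0$ such that
$$(R,v)\mapsto(R,Y_R(v),N_R(v))$$
is a Lipschitz isomorphism from $\br_+\times c_0(\bn^2)$ onto $\{(R,y):0\le y\le R\}\times c_0$.
\end{lemma}

\begin{proof}
The map $(x,a)\mapsto(x',b)=(\min\{x,a\},(a-x)^+-x)$ is a bijection from $\br_+^2$ onto $\br_+\times\br$, with inverse
$$x=\max\{x',-b\},\qquad a=x'+(b+x')^+.$$
Let $c_0^+$ be the positive cone of $c_0$. Given $(x_0,a)\in\br_+\times c_0^+$, let $(x_n,b_n)$ be the image of $(x_{n-1},a_n)$ for $n\ge1$. Then $x_n=\min\{x_0,a_1,\dots,a_n\}\to0$ and $b\in c_0$. Conversely, for $b\in c_0$, the only nonnegative null sequence with $x_{n-1}=\max\{x_n,-b_n\}$ is $x_n=\sup_{k>n}b_k^-$. These formulas show that $I(x_0,a)=b$ is a Lipschitz isomorphism from $\br_+\times c_0^+$ onto $c_0$. Identify $\br_+\times c_0^+$ with $c_0^+$. Then $J(x,w)=I(x,I^{-1}w)$ is a Lipschitz isomorphism from $\br_+\times c_0$ onto $c_0$, and
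$$\|J(x,w)^-\|=x,\qquad J(x,0)=-xe_1.$$

For $R\ge0$ the map $(b,w)\mapsto J(b+R,w)+Re_1$ is a bijection from $[-R,\infty)\times c_0$ onto $c_0$ which preserves the origin. Apply its inverse to each row $v_n$ of $v\in c_0(\bn^2)$. The result is an arbitrary $(w_n)_{n\ge1}\in c_0(c_0)$ together with an arbitrary $b\in c_0$ satisfying $b\ge-R$, and
$$b_n=\|(v_n-Re_1)^-\|-R=-\min\Big\{v_{n,1},\ R+\inf_{k\ge2}v_{n,k}\Big\}.$$
Hence $J^{-1}(b)=(Y_R(v),w_0)$, and this pair ranges over $[0,R]\times c_0$. Put $N_R(v)=(w_n)_{n\ge0}\in c_0(c_0)=c_0$. All the maps used, and their inverses, are jointly Lipschitz in $R$ and their argument.
\end{proof}

In the next lemma it is essential that the constant in \eqref{slow} does not depend on the norm.

\begin{lemma}[Ball absorption lemma]\label{ball}
Let $\tn{\cdot}$ be an equivalent norm on $C$. There is a Lipschitz isomorphism $(D,w)\mapsto(D,\zeta_D(w),n_D(w))$ from $\br_+\times C$ onto $\{(D,\zeta):\tn{\zeta}\le D\}\times C$ such that $n_D(0)=0$ and
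\begin{equation}\label{slow}
\tn{\zeta_D(w)-\zeta_{D'}(w)}\le2|D-D'|.
\end{equation}
\end{lemma}

\begin{proof}
The radial map $\rho(y)=\|y\|y/\tn{y}$, $\rho(0)=0$, is a positively homogeneous Lipschitz isomorphism from $(C,\|\cdot\|)$ onto $(C,\tn{\cdot})$, and $\tn{\rho(y)}=\|y\|$. Let $\delta=1/(2\lip(\rho))$. Let $h$ be the odd function which equals $\delta\log(1+t)$ from $t=0$ until it reaches the value $1$, and has slope $1$ afterwards. Put $h_D(t)=Dh(t/D)$ and $h_0(t)=t$. Since $h$ is bi-Lipschitz and both $h(t)-t$ and $h(t)-th'(t)$ are bounded, $(D,t)\mapsto(D,h_D(t))$ is a Lipschitz automorphism of $\br_+\times\br$.

Regard $w$ as an element of $C([0,1],c_0(\bn^2))$ and let $h_D$ act on its entries. Applying $Y_D$ and $N_D$ at each point of $[0,1]$, set
$$\zeta_D(w)=\rho\big(2Y_D(h_D(w))-D\big),\qquad n_D(w)=N_D(h_D(w)).$$
By Lemma \ref{interval} only \eqref{slow} needs a proof. For $D>0$ one has $\zeta_D(w)=D\rho(u_D)$, where $u_D=2Y_1(h(w/D))-1$ has norm at most $1$. The value of $Y_1$ on an element of $c_0(\bn^2)$ is unchanged when the entries are truncated to $[-1,1]$, and $|th'(t)|\le\delta$ when $|h(t)|<1$. Therefore $u_D$ is a $2\delta$-Lipschitz function of $\log D$, and $D\mapsto\zeta_D(w)$ has Lipschitz constant at most $1+2\delta\lip(\rho)=2$.
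\end{proof}

\subsection{Locally constant perturbations of the identity}

Let $(z_a)_{a\ge1}$ be a dense sequence in a separable subspace $Z$ of a Banach space. For $\eps>0$ and $p$ in the larger space put
\begin{equation}\label{phi}
\varphi^\eps_a(p)=\min\Big\{\eps,\ (3\eps-\|p-z_a\|)^+,\ \min_{b<a}(\|p-z_b\|-\eps)^+\Big\}.
\end{equation}
These functions are $1$-Lipschitz, and $\varphi_a^\eps(p)>0$ implies $\|p-z_a\|<3\eps$. If $\dist(p,Z)<\eps$, then only finitely many of them are nonzero at $p$, and $\varphi^\eps_a(p)=\eps$ for the first $a$ with $\|p-z_a\|\le2\eps$. Point-finite families of this kind go back to the embeddings into $c_0$ of Aharoni \cite{Aharoni} and Assouad \cite{Assouad}.

\begin{proposition}\label{freeze}
Let $Z$ be a separable Banach space which is an absolute Lipschitz retract. There are Lipschitz maps $G\colon Z\times\br_+\times C\to Z$ and $\psi\colon Z\times\br_+\times C\to\br_+$ with the following properties.
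\begin{enumerate}[(i)]
\item $G(\xi,0,f)=\xi$ and $\psi(\xi,\alpha,f)\le\alpha$.
\item Near any point at which $\psi>0$, the map $G$ does not depend on its first variable.
\item The sets $\{f:\psi(\xi,\alpha,f)\ge t\}$, indexed by the triples $(\xi,\alpha,t)$ with $0\le t\le\alpha$, have a parametrization $\Theta_{\xi,\alpha,t}$ by $C$ such that $\Theta_{\xi,\alpha,0}$ is the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega=\bn^3\cup\{\infty\}$ be the one-point compactification of $\bn^3$. We work in $C(K)$ with $K=\Omega^{\bz}$. For $m\in\bz$ put $\eps_m=20^{-m}$ and $K_m=\Omega^{\{i\le m\}}=K_{m-1}\times\Omega$. For $f\in C(K)$ let $f_m\in C(K_m)\subset C(K)$ be obtained by setting all coordinates of index greater than $m$ equal to $\infty$. The operators $\Delta_mf=f_m-f_{m-1}$ are projections of norm at most $2$, and $\Delta_i\Delta_m=0$ for $i\ne m$. The range of $\Delta_m$ is $C(K_{m-1},c_0(\bn^3))$. Define
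$$s_m(f)(k,a)=Y_{12\eps_m}\big(\Delta_mf(k,(a,\cdot,\cdot))\big),\qquad k\in K_{m-1},\ a\in\bn.$$
Lemma \ref{interval}, applied for each $(k,a)$, gives a Lipschitz isomorphism
\begin{equation}\label{chart}
C(K)\simeq\{s\in C(K_{m-1},c_0):0\le s\le12\eps_m\}\times C(K_{m-1},c_0(c_0))\times\ker\Delta_m
\end{equation}
with absolute constants. Its first component is $s_m(f)$ and its last is $f-\Delta_mf$. For $i\ne m$, $s_i(f)$ depends only on the last component. Finally put
$$\theta_{m,a}(\xi)=12\varphi_a^{\eps_m}(\xi),\qquad g_m(\xi,f)=\sup_{k,a}|s_m(f)(k,a)-\theta_{m,a}(\xi)|.$$
The functions $g_m$ are uniformly Lipschitz and $0\le g_m\le12\eps_m$.

\begin{claim}\label{claimG}
There is a Lipschitz map $G$ with $G(\xi,0,f)=\xi$ which does not depend on its first variable near any point where $g_m<2\eps_m$ and $\alpha>19\eps_m$ for some $m$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claimG}]\renewcommand{\qedsymbol}{}
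Regard $Z$ as a subspace of $\ell_\infty$ and identify scalars with constant sequences. Inequalities, suprema, the median $\med$ of three elements, and $Y_R$ are understood coordinatewise. Fix $(\xi,\alpha,f)$. Call a function $U\colon K_m\to\ell_\infty$, not necessarily continuous, \emph{admissible} if $\|U-f_m-\xi\|\le\eps_m$ everywhere. For such $U$ and $k\in K_{m-1}$, write $\eps=\eps_m$ and set
\begin{align*}
u_a&=Y_{12\eps}\big(U(k,(a,\cdot,\cdot))\big),\\
y_a&=Y_{12\eps}\big(f_m(k,(a,\cdot,\cdot))\big)=f_{m-1}(k)+s_m(f)(k,a),\\
w_a&=\med(u_a-4\eps,\ y_a+z_a,\ u_a+4\eps),\\
(S_mU)(k)&=\max\Big\{U(k,\infty),\ \sup_aw_a-(19\eps-\alpha)^+\Big\}.
\end{align*}
By \eqref{Y}, $\|u_a-y_a-\xi\|\le\eps$. Hence
\begin{equation}\label{wa}
w_a\le y_a+\xi+5\eps,\qquad\text{and}\qquad w_a=y_a+z_a\ \text{ if }\|z_a-\xi\|\le3\eps.
\end{equation}
It follows that $-\eps\le S_mU-f_{m-1}-\xi\le17\eps$, so $S_mU$ is admissible on $K_{m-1}$. It also follows that
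\begin{equation}\label{off}
(S_mU)(k)=U(k,\infty)\qquad\text{if }\alpha\le\eps_m.
\end{equation}
The formula for $S_mU$ does not involve $\xi$, and it is built from lattice operations and translations. So, for fixed $\alpha$, if $S_m'$ corresponds to $f'$, then
\begin{equation}\label{lossless}
\|S_mU-S_m'U'\|_\infty\le\max\{\|U-U'\|_\infty,\|f-f'\|\}.
\end{equation}

Let $U_m=\lim_{n\to\infty}S_{m+1}\cdots S_n(f_n+\xi)$. The limit is uniform, because by \eqref{lossless} the terms of index $n$ and $n+1$ differ by at most $\eps_n$. The functions $U_m$ are admissible and $U_{m-1}=S_mU_m$. By \eqref{lossless}, each $U_m$ is $1$-Lipschitz in $\xi$ and in $f$. It is also $1$-Lipschitz in $\alpha$. Indeed, replacing $\alpha$ by $\alpha'>\alpha$ changes $S_iU$, for admissible $U$, by at most the length of $[\alpha,\alpha']\cap[\eps_i,19\eps_i]$, and the intervals $[\eps_i,19\eps_i]$ are disjoint.

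Let $o$ denote the point all of whose coordinates are $\infty$. By \eqref{off}, the vector $G_0(\xi,\alpha,f)=U_m(o)-f(o)$ is the same for all $m$ with $\eps_m\ge\alpha$. The map $G_0$ is Lipschitz, and admissibility gives $G_0(\xi,0,f)=\xi$. Let $G$ be $G_0$ followed by a Lipschitz retraction from $\ell_\infty$ onto $Z$.

Suppose that $g_m(\xi,f)<2\eps$ and $\alpha>19\eps$, where $\eps=\eps_m$. Let $I$ be the finite set of indices $a$ with $\theta_{m,a}(\xi)>0$, and choose $a_0\in I$ with $\theta_{m,a_0}(\xi)=12\eps$. For $(\xi',\alpha',f')$ close to $(\xi,\alpha,f)$ we have $\alpha'>19\eps$, $g_m(\xi,f')<2\eps$, and $\|z_a-\xi'\|<3\eps$ for $a\in I$. At such a point, and for every $k$, \eqref{wa} gives $w_a=y_a+z_a$ for $a\in I$, and
$$w_{a_0}\ge f'_{m-1}(k)+\xi'+7\eps.$$
The right-hand side dominates $U_m(k,\infty)$ and every $w_a$ with $a\notin I$. Thus $U_{m-1}(k)=\max_{a\in I}(y_a+z_a)$, which depends only on $f'$. Since $G$ is computed from $U_{m-1}$, $\alpha'$ and $f'$, the claim follows.
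\end{proof}

Let $\beta$ be the continuous piecewise linear function which vanishes outside $[20,20^5]$, equals $1$ on $[20^2,20^4]$, and is affine on the two remaining intervals. For $t\ge0$ put
\begin{align*}
\psi_0(\xi,\alpha,f)&=\sup_m\big(\min\{2\eps_m-g_m,\ \alpha-19\eps_m\}\big)^+,\\
F(\xi,\alpha,t,f)&=2t+\sum_m\beta(t/\eps_m)g_m-3\cdot20^4\,\psi_0.
\end{align*}
The sum has at most four nonzero terms, lies in $[0,t]$, and is $1$-Lipschitz in $t$. So $F$ is Lipschitz, $F\le3t$, and $F$ increases in $t$ with slope at least $1$ from the value $-3\cdot20^4\psi_0$. Its unique zero $t=\psi_1(\xi,\alpha,f)$ is therefore a Lipschitz function, which is positive only where $\psi_0>0$. Put $\psi=\min\{\alpha,\psi_1\}$. Then (i) holds, and (ii) follows from Claim \ref{claimG}. For $t\le\alpha$, the inequality $\psi\ge t$ is equivalent to $F\le0$. It remains to prove the following.

\begin{claim}\label{claimTheta}
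The sets $\{f:F(\xi,\alpha,t,f)\le0\}$, $0\le t\le\alpha$, have a parametrization by $C(K)$ which is the identity when $t=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claimTheta}]\renewcommand{\qedsymbol}{}
For $\lambda\in[0,1]$ let $E^\lambda=\{f:F\le3\lambda t\}$, so that $E^1=C(K)$. Suppose that $20^2\eps_m\le t\le20^4\eps_m$. Regard $F$ as a function of the real variable $g_m\in[0,12\eps_m]$, the other $g_i$ being fixed. It increases with slope at least $1$. If $g_m\le\eps_m$, then $\psi_0\ge\eps_m$ and so $F\le0$. Consequently
$$E^\lambda=\{f:g_m\le\varrho\},$$
where $\varrho\in[\eps_m,12\eps_m]$ is a Lipschitz function of $(\xi,\alpha,t,\lambda t,f-\Delta_mf)$, with an absolute constant.

Define $\Phi_m^\lambda\colon C(K)\to E^\lambda$ in the coordinates \eqref{chart}. Keep the last two components, and apply to $s(k,a)$ the increasing affine bijection
$$[0,12\eps_m]\longrightarrow[0,12\eps_m]\cap[\theta_{m,a}(\xi)-\varrho,\ \theta_{m,a}(\xi)+\varrho].$$
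The target interval has length at least $\eps_m$, and its left endpoint is $0$ for all but finitely many $a$. Hence $\Phi^\lambda_m$ is a bijection onto $E^\lambda$. It is bi-Lipschitz, and Lipschitz in $(\xi,\alpha,t,\lambda t)$, with absolute constants. It moves points by $O(t)$, and $\Phi_m^1$ is the identity.

For $t\in[20^3\eps_m,20^4\eps_m]$ both $\Phi_m^\lambda$ and $\Phi_{m-1}^\lambda$ are defined. Let $\lambda=\lambda(t)$ increase affinely from $0$ to $1$ on this interval, and set
$$\Theta_{\xi,\alpha,t}=\Phi^0_{m-1}\circ(\Phi^\lambda_{m-1})^{-1}\circ\Phi^\lambda_m.$$
This is a bijection from $C(K)$ onto $E^0$. It equals $\Phi_m^0$ at the left endpoint and $\Phi_{m-1}^0$ at the right endpoint, so the definitions on adjacent intervals agree. It converges uniformly to the identity as $t\to0$. The function $t\lambda(t)$ is $3$-Lipschitz on each interval, so all Lipschitz bounds are independent of $m$. Since the set of triples $(\xi,\alpha,t)$ is convex, $\Theta$ is a parametrization.
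\end{proof}

This gives (iii) and completes the proof of Proposition \ref{freeze}.
\end{proof}

\section{The factor theorem}\label{factor}

Until Theorem \ref{main}, $Z$ is a separable Banach space which is an absolute Lipschitz retract. By the Banach--Mazur theorem we may regard it as a subspace of $C$. Let $r\colon C\to Z$ be an $L$-Lipschitz retraction, $L\ge1$, and write $d(p)=\dist(p,Z)$ and $M=L+1$. The map $p\mapsto p-r(p)$ is $M$-Lipschitz and vanishes on $Z$, so
\begin{equation}\label{near}
\|p-r(p)\|\le Md(p).
\end{equation}
Choose $A\ge1$ such that the maps $G$ and $\psi$ of Proposition \ref{freeze} are $A$-Lipschitz in each variable, and put
$$\eta=\frac1{4AL},\qquad\mu=\frac1{48AL},\qquad c=\mu\eta.$$
For a constant $\kappa\ge1$, to be chosen last, consider the equivalent norm
$$\tn{p}=\|p\|+\kappa d(p)$$
on $C$. It agrees with the original norm on $Z$. Let $\cT$ be the set of sequences $(p_j,D_j)_{j\ge0}$ in $C\times\br_+$ such that
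\begin{equation}\label{T}
\tn{p_{j+1}-r(p_j)}+\frac{D_{j+1}}c\le D_j\qquad(j\ge0).
\end{equation}
Such a sequence satisfies $d(p_{j+1})\le D_j\le c^jD_0$. By \eqref{near} and \eqref{T}, $(p_j)$ belongs to the Banach space $\cP$ of sequences in $C$ that converge to a point of $Z$. Thus $\cT\subset\cP\times c_0$. We describe $\cT$ in two ways, first from its initial term and then from its limit.

\begin{proposition}\label{forward}
For every $\kappa\ge1$ one has $\cT\times C\simeq C$.
\end{proposition}

\begin{proof}
We first define one step of a recursion. Let $B=C\oplus C\oplus c_0(\bn^2)$ and $B'=C\oplus C\oplus c_0$. Fix $(q,D)\in Z\times\br_+$ and $(w,f,v)\in B$. With $\zeta_D$ as in Lemma \ref{ball}, let $p\in C$ be the solution of
\begin{equation}\label{step}
p=G(q,\alpha,f)+\zeta_D(w),\qquad\text{where }\ \alpha=\eta\,(D-\tn{p-q})^+.
\end{equation}
Since $G$ takes values in $Z$, the right-hand side is a $\frac14$-contraction in $p$ for $\tn{\cdot}$. So $p$ exists, is unique, and is a Lipschitz function of the data. Moreover $p\mapsto p-G(q,\alpha,f)$ is a bijection of $C$ which equals $p-q$ when $\tn{p-q}>D$. It therefore maps the ball $\{\tn{p-q}\le D\}$ onto the ball $\{\tn{\zeta}\le D\}$. Next put
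$$R=\psi(q,\alpha,f),\qquad t=Y_R(v)\in[0,R],\qquad D'=\mu t,$$
and call $\big(n_D(w),\Theta_{q,\alpha,t}^{-1}(f),N_R(v)\big)\in B'$ the \emph{remainder}.

\begin{claim}\label{onestep}
The map which sends $(q,D,w,f,v)$ to $(q,D,p,D')$ and the remainder is a Lipschitz isomorphism from $Z\times\br_+\times B$ onto
$$\{(q,D,p,D')\in Z\times\br_+\times C\times\br_+:\ \tn{p-q}+D'/c\le D\}\times B'.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{onestep}]\renewcommand{\qedsymbol}{}
The map is Lipschitz, and the displayed inequality says exactly that $\tn{p-q}\le D$ and $t\le\alpha$. Conversely, a point $(q,D,p,D')$ satisfying it determines $\alpha$ and $t\le\alpha$. The second component of the remainder then determines $f$ with $R=\psi(q,\alpha,f)\ge t$, by Proposition \ref{freeze}(iii). The vector $\zeta=p-G(q,\alpha,f)$ satisfies $\tn{\zeta}\le D$. Now Lemma \ref{ball} recovers $w$ from $\zeta$ and the first component, and Lemma \ref{interval} recovers $v$ from $t$ and the third. Each of these operations is Lipschitz.
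\end{proof}

Start with $(p_0,D_0)\in C\times\br_+$ and $(w_j,f_j,v_j)_{j\ge0}\in c_0(B)$. At stage $j$ apply the step to $q_j=r(p_j)$, $D_j$ and $(w_j,f_j,v_j)$, and call the result $(p_{j+1},D_{j+1})$. When $D=0$ the zero element of $B$ has remainder zero. By Claim \ref{onestep} and the fact that $D_j\to0$, null sequences in $B$ correspond exactly to null sequences of remainders. We obtain a bijection
$$\Gamma\colon C\times\br_+\times c_0(B)\longrightarrow\cT\times c_0(B').$$
Its inverse is Lipschitz, because $(w_j,f_j,v_j)$ is a fixed Lipschitz function of $(p_j,D_j,p_{j+1},D_{j+1})$ and the $j$th remainder.

\begin{claim}\label{lipGamma}
The map $\Gamma$ is Lipschitz.
\end{claim}

\begin{proof}[Proof of Claim \ref{lipGamma}]\renewcommand{\qedsymbol}{}
By Claim \ref{onestep} it suffices to show that $p_j$ and $D_j$ are Lipschitz uniformly in $j$. The domain of $\Gamma$ is convex, so we restrict to a segment parametrized by arclength. For each $j$, all the quantities at stage $j$ are then Lipschitz curves. The \emph{speed} of a curve $u$ at $s$ is $\limsup_{h\to0}\|u(s+h)-u(s)\|/|h|$. A bound for the speed of a Lipschitz curve at almost every point bounds its Lipschitz constant, as one sees by composing with linear functionals.

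Let $x_j$ and $y_j$ be the speeds of $q_j$ and $D_j$, and let $\pi_j$ be the speed of $p_{j+1}$ for $\tn{\cdot}$. Below, $O(1)$ denotes a bound that may depend on $\kappa$ but not on $j$ or on the segment. The speed of $\alpha$ at stage $j$ is at most $\eta(x_j+y_j+\pi_j)$. So \eqref{step} and \eqref{slow} give
\begin{equation}\label{speed}
\pi_j\le Ax_j+\frac{x_j+y_j+\pi_j}{4L}+2y_j+O(1).
\end{equation}
Together with \eqref{Y} and the definition of $D_{j+1}$, this yields
\begin{equation}\label{always}
\begin{gathered}
\pi_j\le2Ax_j+3y_j+O(1),\qquad x_{j+1}\le L\pi_j,\\
y_{j+1}\le2A\mu(x_j+y_j)+O(1).
\end{gathered}
\end{equation}
If $D_{j+1}>0$, then $\psi>0$ at stage $j$. By Proposition \ref{freeze}(ii) the term $Ax_j$ can then be removed from \eqref{speed}, and
$$x_{j+1}\le\tfrac13x_j+3Ly_j+O(1).$$
Put $e_j=x_j+6Ly_j$. Since $12AL\mu=\frac14$, we obtain
\begin{equation}\label{contract}
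e_{j+1}\le\tfrac34e_j+O(1)\qquad\text{whenever }D_{j+1}>0.
\end{equation}

We have $e_0\le7L$. At a point where no $D_j$ vanishes, \eqref{contract} bounds all the speeds. At any other point let $n$ be the first index with $D_n=0$. Then \eqref{contract} bounds $e_j$ for $j<n$, and one application of \eqref{always} bounds $e_n$. On the set $\{D_n=0\}$, \eqref{T} forces $D_j=0$ and $p_{j+1}=q_n$ for all $j\ge n$. Two Lipschitz curves that agree on a set have the same speed at each of its density points. So at almost every point all the speeds are $O(1)$.
\end{proof}

The domain of $\Gamma$ is Lipschitz isomorphic to $C$ by Lemma \ref{interval}, and $c_0(B')$ is isomorphic to $C$. This proves Proposition \ref{forward}.
\end{proof}

The retraction in \eqref{T} prevents $\cT$ from being invariant under translations by $Z$. By \eqref{near} the defect is of order $d(p_j)$. When $\kappa$ is large, it can be compensated by a small relative change of $d(p_j)$.

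\begin{proposition}\label{backward}
If $\kappa$ is large enough in terms of $L$ and $c$, then $\cT\simeq Z\times\cT'$ for some metric space $\cT'$.
\end{proposition}

\begin{proof}
Replace $D_j$ by $H_j=D_j/c+\kappa d(p_j)$. This is a Lipschitz automorphism of $\cP\times c_0$. Put
\begin{align*}
\sigma_j(p,H)&=cH_j-c\kappa d(p_j)-\|p_{j+1}-r(p_j)\|-H_{j+1},\\
\sigma^0_j(p,H)&=cH_j-c\kappa d(p_j)-\|p_{j+1}-p_j\|-H_{j+1}.
\end{align*}
Condition \eqref{T} reads $\sigma_j\ge0$. Note that
\begin{equation}\label{positive}
\text{if $H_{j+1}\ge0$ and one of $\sigma_j,\sigma_j^0$ is nonnegative, then $H_j\ge\kappa d(p_j)$.}
\end{equation}
Hence in the new coordinates $\cT=\{H\ge0,\ \sigma\ge0\}$. The set $\cT^0=\{H\ge0,\ \sigma^0\ge0\}$ is invariant under adding one vector of $Z$ to all the $p_j$. Therefore $\cT^0\simeq Z\times\cT'$, where $\cT'$ is the part of $\cT^0$ on which $\lim p_j=0$. We show that $\cT\simeq\cT^0$.

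For $x\in C\setminus Z$ put $e(x)=(x-r(x))/d(x)$, so that $\|e(x)\|\le M$. For $u\in\br$ put $\nu(x,u)=\bar u\,e(x)$, where $\bar u$ is $u$ truncated to the interval of center $0$ and radius $d(x)/(12M)$. Put $\nu(x,u)=0$ for $x\in Z$. For $x,x'\notin Z$,
$$d(x)\|e(x)-e(x')\|=\big\|(x-r(x))-(x'-r(x'))+(d(x')-d(x))e(x')\big\|\le2M\|x-x'\|.$$
It follows that, for all $x,x'\in C$,
\begin{equation}\label{nu}
\|\nu(x,u)\|\le\frac{d(x)}{12},\qquad\|\nu(x,u)-\nu(x',u')\|\le M|u-u'|+\frac{\|x-x'\|}4.
\end{equation}
Since $e(x)\equiv x/d(x)$ modulo $Z$, we also have
\begin{equation}\label{dist}
d(x+\nu(x,u))=d(x)+u\qquad\text{if }|u|\le\frac{d(x)}{12M}.
\end{equation}

For $(p,u)\in\cP\times c_0$ define $\tilde p_j=p_j+\nu(p_j,u_j)$, $h_0=0$, and
\begin{align*}
h_{j+1}&=\|p_{j+1}-r(p_j)\|-\|\tilde p_{j+1}-r(p_j)\|,\\
\Xi_j(p,u)&=ch_j+\|\tilde p_{j+1}-r(p_j)\|-\|\tilde p_{j+1}-\tilde p_j\|.
\end{align*}
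By \eqref{near} and \eqref{nu}, $|h_j|\le d(p_j)/12$ and $|\Xi_j|\le2Md(p_j)$. So $\Xi$ maps $\cP\times c_0$ to $c_0$, and its Lipschitz constant is bounded in terms of $L$ alone. For $c\kappa$ large, the contraction principle gives a unique solution $u=u(p)$ of
\begin{equation}\label{fixed}
c\kappa\,u=\Xi(p,u),
\end{equation}
and this solution satisfies $|u_j|\le d(p_j)/(12M)$ and $\lip(u)\le1/(4M)$.

Substitute $u=u(p)$ in $\tilde p$ and $h$. By \eqref{nu}, the map $p\mapsto\tilde p-p$ is $\frac12$-Lipschitz on the Banach space $\cP$. Hence
$$(p,H)\mapsto(\tilde p,\tilde H),\qquad\tilde H=H+h,$$
is a Lipschitz automorphism of $\cP\times c_0$. By \eqref{dist} and \eqref{fixed},
\begin{align*}
\sigma_j^0(\tilde p,\tilde H)&=cH_j+ch_j-c\kappa d(p_j)-\Xi_j-\|\tilde p_{j+1}-\tilde p_j\|-H_{j+1}-h_{j+1}\\
&=cH_j-c\kappa d(p_j)-\|\tilde p_{j+1}-r(p_j)\|-H_{j+1}-h_{j+1}=\sigma_j(p,H).
\end{align*}
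If $(p,H)\in\cT$, then $H_j\ge\kappa d(p_j)\ge|h_j|$ by \eqref{positive}, so $\tilde H\ge0$. Conversely, if $(\tilde p,\tilde H)\in\cT^0$, then $\tilde H_j\ge\kappa d(\tilde p_j)\ge d(p_j)/2\ge|h_j|$, so $H\ge0$. The automorphism therefore maps $\cT$ onto $\cT^0$.
\end{proof}

\begin{theorem}\label{main}
For a Banach space $Z$ the following assertions are equivalent:
\begin{enumerate}[(i)]
\item $Z$ is a separable absolute Lipschitz retract,
\item $Z\times F\simeq C[0,1]$ for some metric space $F$,
\item $Z\oplus C[0,1]\simeq C[0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). The constant $c$ does not depend on $\kappa$, so Propositions \ref{forward} and \ref{backward} hold for the same $\kappa$. They give (ii) with $F=\cT'\times C$.

Assume (ii). We use Pe\l czy\'nski's decomposition argument. Fix $o\in F$. After a translation in $C$, the Lipschitz isomorphism sends $(0,o)$ to $0$. Let $c_0(F)$ be the space of sequences in $F$ that converge to $o$. Applying the isomorphism in each coordinate gives
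$$c_0(C)\simeq c_0(Z)\times c_0(F)\simeq Z\times c_0(Z)\times c_0(F)\simeq Z\times c_0(C),$$
which is (iii).

If (iii) holds, then $Z$ is Lipschitz isomorphic to a Lipschitz retract of $C$. Since $C$ is a separable absolute Lipschitz retract, so is $Z$.
\end{proof}

\begin{rem}
The constants in the proof depend only on the Lipschitz constants of the retractions from $\ell_\infty$ and from $C$ onto $Z$. So the distortion in (iii) is bounded by a function of the absolute retraction constant of $Z$.
\end{rem}

\section{Applications}\label{app}

\subsection{Spaces Lipschitz isomorphic to $C[0,1]$}

Pe\l czy\'nski \cite{Pelczynski} proved that a separable Banach space $X$ with a subspace isomorphic to $C$ has a complemented subspace isomorphic to $C$. Such a space is linearly isomorphic to $X\oplus C$, and Theorem \ref{main} gives the following characterization.

\begin{theorem}\label{characterization}
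Let $X$ be a Banach space with a subspace isomorphic to $C[0,1]$. Then $X\simeq C[0,1]$ if and only if $X$ is a separable absolute Lipschitz retract.
\end{theorem}

\begin{corollary}
For a Banach space $Z\ne\{0\}$, one has $C([0,1],Z)\simeq C[0,1]$ if and only if $Z$ is a separable absolute Lipschitz retract.
\end{corollary}

\begin{proof}
The condition is necessary because $Z$ is complemented in $C([0,1],Z)$. Conversely, composition with a Lipschitz retraction from $C$ onto $Z$ retracts $C([0,1]^2)$ onto $C([0,1],Z)$. This last space contains $C$, so Theorem \ref{characterization} applies.
\end{proof}

A \emph{Lindenstrauss space} is a Banach space whose dual is isometric to some $L_1(\mu)$. In such a space every finite family of pairwise intersecting closed balls has a common point \cite{Lmem}. The next proposition places the separable ones within the scope of Theorem \ref{main}.

\begin{proposition}\label{lind}
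Every separable Lindenstrauss space is an absolute Lipschitz retract.
\end{proposition}

\begin{proof}
Regard the space as a proper subspace $Z$ of $C$ and write $d(p)=\dist(p,Z)$. It suffices to find a Lipschitz retraction from $C$ onto $Z$. With the notation of \eqref{phi}, for $\eps\in2^{\bz}$ and $a\in\bn$ put
\begin{align*}
\tau_a^\eps(p)&=\max\Big\{\eps,\ 20d(p)-20\min\{\varphi_a^\eps(p),2(\eps-d(p))^+\}\Big\},\\
R_a^\eps(p)&=\|p-z_a\|+\tau_a^\eps(p).
\end{align*}
The functions $R^\eps_a$ are $61$-Lipschitz. Let $B_a^\eps(p)$ be the closed ball of $Z$ with center $z_a$ and radius $R_a^\eps(p)$. For fixed $p$ these balls intersect pairwise.

Fix $p\notin Z$. Call $(\eps,a)$ \emph{active} if $\tau_a^\eps(p)<20d(p)$. This requires $d(p)<\eps<20d(p)$ and $\varphi_a^\eps(p)>0$, so there are finitely many active pairs. Choose $\eps\in[2d(p),4d(p))$ and $a$ with $\varphi_a^\eps(p)=\eps$. Then $\tau_a^\eps(p)=\eps$, this pair is active, and every $x\in B_a^\eps(p)$ satisfies $\|x-p\|\le5\eps\le20d(p)$. Such an $x$ lies in every inactive ball. So a point of the finitely many active balls lies in all the balls.

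Let $(p_n)$ be a sequence in $C\setminus Z$ which is dense in $C$. Choose inductively $r(p_n)$ in all the balls $B_a^\eps(p_n)$, with $\|r(p_n)-r(p_k)\|\le61\|p_n-p_k\|$ for $k<n$. Only finitely many balls are involved. They intersect pairwise, by the induction hypothesis and the inequality
$$\|r(p_k)-z_a\|\le R_a^\eps(p_k)\le R_a^\eps(p_n)+61\|p_n-p_k\|.$$
So the choice is possible. The map $r$ is Lipschitz and $\|r(p_n)-p_n\|\le20d(p_n)$. Its continuous extension to $C$ is a retraction onto $Z$.
\end{proof}

\subsection{Ultrapowers of uniformly homeomorphic spaces}

Ribe \cite{Ribe} proved that uniformly homeomorphic Banach spaces are crudely finitely representable in each other. Heinrich and Mankiewicz \cite{HM} showed that such spaces have Lipschitz isomorphic ultrapowers. This left the question whether they have linearly isomorphic ultrapowers. The obstructions used in \cite{OAI1} and \cite{OAI2} do not decide it. They consist in the presence of a given subspace in one space and not in the other, and by Ribe's theorem such a difference disappears in suitable ultrapowers.

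Let $\bg$ be the Gurari\u{\i} space \cite{Gurarii}. It is a separable Lindenstrauss space which contains an isometric copy of every separable Banach space. The following result was stated by Henson and Moore \cite{HensonMoore} and proved by Avil\'es, Cabello S\'anchez, Castillo, Gonz\'alez and Moreno. It rests on an example of Benyamini and Lindenstrauss \cite{BL72}.

\begin{theorem}[{\cite[Section 4]{ACCGM}}]\label{known}
No ultrapower of $\bg$ is linearly isomorphic to a complemented subspace of a $C(K)$-space.
\end{theorem}

\begin{theorem}\label{ultra}
The spaces $\bg$ and $C[0,1]$ are Lipschitz isomorphic, and hence uniformly homeomorphic. No ultrapower of $\bg$ is linearly isomorphic to an ultrapower of $C[0,1]$, or even to a complemented subspace of one.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{lind} and Theorem \ref{characterization}. The second follows from Theorem \ref{known}, since every ultrapower of $C[0,1]$ is isometric to a $C(K)$-space.
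\end{proof}

The linear structure of $Z$ is used in Section \ref{factor}, through the norm $\tn{\cdot}$ and the translations in Proposition \ref{backward}. Our argument does not cover arbitrary metric spaces.

\begin{problem}
Is $M\times C[0,1]\simeq C[0,1]$ for every separable metric space $M$ which is an absolute Lipschitz retract?
\end{problem}

\end{document}
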